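# Almost normal bridge surfaces of bounded weight, and the bridge number of every link

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilson proved that weakly incompressible bridge surfaces can be made almost normal. We show that *all* bridge surfaces of bounded genus and bridge number are, up to homeomorphism, almost normal surfaces of bounded weight in one constructible triangulation. No hyperbolicity is assumed. It follows that the bridge number of every link in $S^3$ is computable. The main tool is that a normal surface is a subcomplex of a new triangulation of quadratic size, however large its weight.

## 1. Introduction

Three-manifolds and embedded surfaces are compact and orientable, surfaces are properly embedded, and triangulations are simplicial. We use freely the equivalence of the tame topological and PL categories in dimension three. Constants in $O(\cdot)$ are universal, and $\beta(S)=b_0(S)+b_1(S)$.

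A surface is *almost normal* if it is normal except for exactly one piece, which is an octagon or two normal discs joined by a tube parallel to an edge. Its *weight* is the number of its intersections with the 1-skeleton.

Let $L$ be a nonempty link in a closed connected 3-manifold $M$, with exterior $X$. A *$(g,b)$-bridge surface* is a genus $g$ Heegaard surface of $M$ such that $L$ meets each handlebody in $b$ trivial arcs. We identify it with its intersection with $X$. It is *weakly incompressible* if any two compressing discs in $X$ on opposite sides meet. Two bridge surfaces are *equivalent* if a homeomorphism of $(M,L)$ takes one to the other.

### Previous results

* Wilson [Wi] considered a knot with $M$ and $X$ irreducible. For each $b$ he found a triangulation of $X$ in which every weakly incompressible bridge surface with at most $b$ bridges is isotopic to an almost normal surface, provided its underlying Heegaard splitting is irreducible.
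* Bachman, Derby-Talbot and Sedgwick [BDS] obtained almost normal form, in any triangulation, for surfaces that are both strongly irreducible and $\partial$-strongly irreducible. Neither [Wi] nor [BDS] bounds the weight.
* Coward [Co], after a partial result of Bachman [Ba], proved that a *hyperbolic knot in $S^3$* has finitely many $b$-bridge *spheres* up to isotopy, and that they can be listed. So the bridge number of a hyperbolic knot is computable.
* Jang found links with infinitely many non-isotopic 3-bridge spheres [Ja1]. She proved that a prime non-split link has finitely many 3-bridge spheres up to homeomorphism [Ja2].

### New results

**Theorem A.** *Suppose that $X$ is irreducible and that no meridian bounds a disc in $X$. Let $M$ be triangulated with $t$ tetrahedra and with $L$ in the 1-skeleton. Fix $g$ and $b$, put $N=t+g+b$, and let $\mathcal B$ be the set of all bridge surfaces of genus at most $g$ with at most $b$ bridges. There is an algorithm that constructs a triangulation $\mathcal T$ of $X$ such that:*

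**(a)** *every weakly incompressible bridge surface with at most $b$ bridges, of any genus, is isotopic to an almost normal surface;*

**(b)** *every member of $\mathcal B$, weakly incompressible or not, is equivalent to an almost normal bridge surface meeting each edge of $\mathcal T$ at most twice.*

*Moreover:*

**(c)** *$\mathcal B$ has at most $2^{O(N^9)}$ equivalence classes, and an algorithm lists representatives of all of them, possibly with repetitions;*

**(d)** *each weakly incompressible member of $\mathcal B$ is a subcomplex of some triangulation of $X$ with $O(N^2)$ tetrahedra.*

The condition on meridians is automatic when $M$ is irreducible, so (a) contains Wilson's theorem. Its proof adapts known methods. The main advance is (b)–(d). By Jang's examples, "equivalent" cannot be replaced by "isotopic" in (b) or (c).

**Corollary B.**

1. *The bridge number of every link in $S^3$ is computable. So is the least $b$ for which a given non-split link in $S^3$ has a $(g,b)$-bridge surface, for each $g$.*
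2. *If $X$ is hyperbolic, then $\mathcal B$ is finite up to isotopy, and there is a triangulation for which (b) holds with "isotopic" in place of "equivalent".*

Call the boundary of a surface *sparse* if it consists of normal curves that together meet each edge at most once. Empty boundary is allowed. The key new ingredient is the following.

**Theorem C.** *Let $\mathcal T$ be a triangulation of a 3-manifold $Y$ with $n$ tetrahedra, and let $S$ be a normal or almost normal surface with sparse boundary. Then $Y$ has a triangulation with $O((n+\beta(S))^2)$ tetrahedra in which $S$, and every simplex of $\mathcal T$ in $\partial Y$, is a subcomplex.*

The bound does not involve the weight of $S$. This removes the need to control normal tori, which is where [Co] uses hyperbolicity.

## 2. Proof of Theorem C

Apart from $O(n)$ pieces, the complement of $S$ is an $I$-bundle. This idea goes back to Kneser and Haken; compare the parallelity bundle of [La2]. We cut the base of the bundle into discs along shortest paths, as in [EW]. The difficulty is that the cuts on the two sides of $S$ could cross many times. We show that all of them are minimising geodesics of a single metric on $S$, so they cross rarely. Shortest paths are used to control crossings of graphs on surfaces in [HKMT].

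Put $m=n+\beta(S)$.

**Step 1: chambers.** If $S$ has a tube, remove it until Step 6 and *mark* the two normal discs that it joined. Mark the octagon, if there is one, and every disc meeting $\partial Y$. By sparseness, each tetrahedron has at most eight marked discs.

The surface cuts the tetrahedra into balls, called *chambers*. A chamber is *thin* if it lies between two parallel unmarked discs, and *thick* otherwise. The discs in a tetrahedron form at most five parallel families. Hence there are $O(n)$ thick chambers, each with $O(1)$ faces and edges. Thin chambers miss $\partial Y$.

**Step 2: a metric.** Let $S^\circ=S-\mathcal T^1$. Identify each disc, minus its corners, with a regular ideal hyperbolic polygon. Each side has a *midpoint*, the foot of the perpendicular from the centre. Choose the identifications so that adjacent polygons are glued by isometries matching midpoints.

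The horocycles through the midpoints fit together and bound neighbourhoods of the punctures with disjoint interiors. Thus $S^\circ$ is a complete hyperbolic surface with geodesic boundary.

Depth in these neighbourhoods, extended by zero, is a 1-Lipschitz function. It grows at unit speed along each half of a side. So *every half-side is a minimising ray*.

We also use the following fact.

> **(G)** Two minimising geodesic segments or rays in $S^\circ$ intersect in at most two components.

Indeed, suppose they share points $x\ne y$ and their subarcs from $x$ to $y$ differ. If $x$ or $y$ were interior to either geodesic, exchanging the subarcs would give a minimising path with a corner. So the intersection is connected or consists of two common endpoints.

**Step 3: the bundle.** Write each thin chamber as $P\times I$, with $P$ a polygon, so that the fibres identify its two discs isometrically. Choose the fibrations first on the side rectangles, so that they agree for adjacent chambers.

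Take the disjoint union of the polygons $P$, and glue two sides whenever the corresponding chambers share a rectangle. This gives a compact, possibly non-orientable, surface $\Sigma$. The thin chambers form an $I$-bundle over it. Let $\widetilde\Sigma\to\Sigma$ be the associated $\partial I$-bundle.

Write $\Sigma^\circ$ and $\widetilde\Sigma^\circ$ for these surfaces with the corners removed. Then $\widetilde\Sigma^\circ$ is a union of polygons in $S^\circ\times\{+,-\}$, where the sign records the side on which the thin chamber lies. The double cover $\widetilde\Sigma^\circ\to\Sigma^\circ$ is a local isometry.

Each side in $\partial\Sigma$ corresponds to a face of a thick chamber, so $\widetilde\Sigma$ has $O(n)$ boundary circles. Its interior embeds in two copies of $S$. So its total genus and its number of closed components are $O(\beta(S))$. Since $\chi(\widetilde\Sigma)=2\chi(\Sigma)$, the mod 2 Betti numbers of $\Sigma$ are $O(m)$.

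**Step 4: cutting the base.** Call a geodesic segment in $\Sigma^\circ$ *good* if both of its lifts are minimising in $S^\circ$. Near any point, all sufficiently short segments are good. Let $B$ be the union of $\partial\Sigma$ and one short good segment in each closed component of $\Sigma$. By completeness, every $x\in\Sigma^\circ$ has a shortest path $\sigma_x$ to $B$ in $\Sigma^\circ$.

*The path $\sigma_x$ is good.* Let a lift of it run from $\tilde x$ to $\tilde y$, and let $\rho$ be any path between these points in the relevant copy of $S^\circ$. The preimage $\widetilde B$ of $B$ contains $\tilde y$ and the frontier of $\widetilde\Sigma^\circ$. So $\rho$ stays in $\widetilde\Sigma^\circ$ until it first meets $\widetilde B$. That initial part projects to a path from $x$ to $B$, and so is at least as long as $\sigma_x$.

Use mod 2 coefficients. The group $H_1(\Sigma,B)$ is generated by paths with ends on $B$. These can be taken to avoid the corners and to be concatenations of good segments. Join each break point $x$ to $B$ by $\sigma_x$. This shows that $H_1(\Sigma,B)$ is generated by paths
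$$\sigma_x^{-1}\cdot[x,y]\cdot\sigma_y$$
made of at most three good segments. Choose a basis consisting of such paths. It has $O(m)$ elements. Let $\Gamma$ be the union of $B$ and these paths. By (G), it is a finite graph.

The map $H_1(\Gamma,B)\to H_1(\Sigma,B)$ is onto and $H_0(\Gamma,B)=0$, so $H_1(\Sigma,\Gamma)=0$. By duality, $H^1(\Sigma-\Gamma)=0$. As $\Gamma$ meets every component of $\Sigma$, each component of $\Sigma-\Gamma$ is an open disc.

**Step 5: counting cells.** Let $\Lambda\subset S$ be the union of the lifts of $\Gamma$ and the boundaries of all discs of $S$ that are faces of thick chambers. Apart from $O(n)$ corners, $\Lambda$ is a union of $O(m)$ minimising segments and rays. By (G), it is a graph with $O(m^2)$ vertices and edges. The same is therefore true of $\Gamma$.

Make the lifts of the vertices of $\Gamma$ vertices of $\Lambda$. Add $O(m^2)$ further edges to $\Lambda$ so that its complementary regions in $S$ are discs.

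Now $Y$ is a union of polyhedra glued along faces. They are the thick chambers and the products $Q\times I$, where $Q$ runs over the polygons obtained by cutting $\Sigma$ along $\Gamma$. Faces in $S$ are subdivided by $\Lambda$, and there is one vertical rectangle over each edge of $\Gamma$.

We count the sides of all 2-cells. An edge of $\Lambda$ occurs at most four times: twice within $S$, and once on each side of $S$. The sides not in $S$ number two for each vertical rectangle, plus $O(n)$. The total is $O(m^2)$.

Cone off the 2-cells and then the 3-cells, and subdivide barycentrically twice. This gives a triangulation with $O(m^2)$ tetrahedra. The surface $S$, the thick chambers, and their faces and edges are subcomplexes. Hence so is each simplex of $\mathcal T$ in $\partial Y$.

**Step 6: the tube.** A removed tube lies in a thick chamber. Retriangulate that ball as the cone on its boundary. Two cone edges, ending at interior vertices of the two marked discs, form an unknotted arc isotopic to the core of the tube. After two more subdivisions, a tube about this arc is simplicial. Moving the triangulation by an isotopy fixed on $\partial Y$ makes the original surface a subcomplex. ∎

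## 3. Normalisation with fixed boundary

A connected separating surface is *strongly irreducible* if it has compressing discs on both sides and any two on opposite sides meet. We need a version of the Rubinstein–Stocking theorem [St] with fixed boundary and no hypothesis on $\partial$-compressions. The proof follows the strategy of [BDS].

**Proposition 1.** *Let $Y$ be a connected irreducible 3-manifold with triangulation $\mathcal T$. Let $S$ be a surface with sparse boundary, no component of which lies in a ball in $\operatorname{int}Y$.*

1. *If $S$ is incompressible, it is isotopic rel boundary to a normal surface.*
2. *If $S$ is strongly irreducible, it is isotopic rel boundary to an almost normal surface.*

### Preliminaries

The exterior of $\mathcal T^1$ is a handlebody, so $Y-\mathcal T^1$ is irreducible.

A *reducing disc* is a compressing disc for $S-\mathcal T^1$ in $Y-\mathcal T^1$. It is *honest* if its boundary is essential in $S$. If $D$ is dishonest, then $\partial D$ bounds a disc $D'\subset S$. The surface $S/D=(S-D')\cup D$ is isotopic to $S$ rel boundary and has smaller weight.

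An *edge disc* is a disc with interior disjoint from $S\cup\mathcal T^1$, bounded by an arc in $S$ and a segment of an edge between consecutive points of $S$. By sparseness, this edge is not in $\partial Y$. The frontier of a neighbourhood of an edge disc, on its side of $S$, is a dishonest reducing disc. Reducing along it pushes $S$ across the edge disc.

Suppose $S$ is transverse to $\mathcal T$. A circle of intersection with a face is *trivial* if it bounds a disc in $S-\mathcal T^1$. A *piece* is a component of the intersection of $S$ with a tetrahedron.

Recall the normal curves on the boundary of a tetrahedron [Th, St]. Those of length 3 or 4 meet each edge at most once. The others, called *long*, either have length 8 and meet some edge twice, or meet some edge at least three times. Disjoint normal curves of length greater than 3 are parallel.

**(N1)** *If the faces contain a nontrivial circle or a non-normal arc, then one such curve is the boundary of a reducing disc or the arc of an edge disc. Otherwise, all circles can be removed by an isotopy fixing the arcs.*

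Take an innermost nontrivial circle or, if there is none, an outermost non-normal arc. It cuts off a disc in the face whose interior meets $S$ only in trivial circles. Remove these by the usual disc exchanges. The second assertion is the innermost circle argument in the irreducible manifold $Y-\mathcal T^1$.

Now suppose that $S$ meets the faces only in normal arcs. For a tetrahedron $\Delta$, call a curve of $S\cap\partial\Delta$ *bad* if it does not bound a disc piece in $\Delta$. The *rim* of a curve is a parallel curve on $S$ just inside $\Delta$.

**(N2)** *If a bad curve bounds a disc $O\subset\partial\Delta$ containing no other bad curve, then its rim bounds a reducing disc in $\Delta$, on the side of $S$ determined by $O$.*

Push $O$ into $\Delta$, past the disc pieces with boundary in $O$. The rim is essential in $S-\mathcal T^1$, since it has punctures next to it on one side and a non-disc piece on the other.

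**(N3)** *Suppose also that all pieces are discs. A tetrahedron contains an edge disc if and only if it contains a long piece. If $S$ has a reducing disc, then some tetrahedron contains an edge disc on the same side.*

If a piece meets an edge twice, take a minimal segment of that edge with both ends on one piece. Any other piece crosses this segment an even number of times, and hence not at all. So the segment lies on the boundary of a chamber and belongs to an edge disc there. The converse is clear.

For the last assertion, choose a reducing disc on the given side that meets the faces in as few curves as possible. It must meet them. By surgery, there are no circles of intersection, and no arcs with both ends on the same normal arc. An outermost subdisc therefore lies in a chamber and joins two distinct normal arcs of one piece across a region of a face. Any two normal arcs bordering such a region are joined by an edge segment in its boundary. This segment gives the edge disc.

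**Proof of Proposition 1(1).** A least weight representative has no reducing discs, and hence no edge discs. By (N1)–(N3), it is normal once trivial circles are removed. ∎

### Proof of Proposition 1(2)

Label the sides of $S$ by $+$ and $-$. A *position* is a surface isotopic to $S$ rel boundary and transverse to $\mathcal T^1$, with the labels carried along. Positions are considered up to isotopy transverse to $\mathcal T^1$.

**Step 1.** *Some position has the following property.*

> $(*)$ There are reducing discs on both sides, and any two reducing or edge discs on opposite sides meet at a point off $\mathcal T^1$.

Suppose not. Starting from a position, repeatedly choose a reducing disc $D$. If $D$ is honest, stop and output its sign. If it is dishonest, replace $S$ by $S/D$. If there is no reducing disc, output the position. We prove by induction on weight that the output is independent of the choices. This is Newman's confluence argument.

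By induction, the output $o(D)$ after first choosing $D$ is well defined. If $D$ and $E$ are disjoint, then $o(D)=o(E)$, by the following cases.

* If both are honest, they have the same sign by strong irreducibility.
* If only $E$ is honest, it remains an honest disc of the same sign for $S/D$.
* If both are dishonest, the discs $D',E'\subset S$ are disjoint or nested. If they are disjoint, then $(S/D)/E=(S/E)/D$. If $D'\subset E'$, then either $(S/D)/E=S/E$, or $E'-D'$ misses $\mathcal T^1$ and $S/D$, $S/E$ are the same position.

Outermost arc surgery joins any two reducing discs on one side by a sequence of reducing discs in which consecutive ones are disjoint. So $o$ is constant on each side.

Suppose both sides have reducing discs. Since $(*)$ fails, either two reducing discs on opposite sides are disjoint, or two edge discs on opposite sides meet in a single point of $\mathcal T^1$. In the second case they form a cancelling pair, and pushing across either gives the same position. In both cases the two values of $o$ agree. This completes the induction.

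In particular, pushing across an edge disc does not change the output. Now take a compressing disc on the $+$ side of $S$. Finger moves of $S$ along arcs in this disc make the disc disjoint from $\mathcal T^1$. Each move is the inverse of a push across an edge disc. So the output of $S$ is $+$. By symmetry it is also $-$, a contradiction.

**Step 2.** Fix a position satisfying $(*)$. A reducing disc can be shrunk into the interior of a tetrahedron by an isotopy supported away from $\mathcal T^1\cup\partial Y$. So there is a generic isotopy $S_u$, $0\le u\le1$, fixed near $\mathcal T^1\cup\partial Y$, such that $S_0$ has a $+$ reducing disc and $S_1$ has a $-$ reducing disc, each inside a tetrahedron.

Identify all the $S_u$ with $S$. Their intersections with the faces change at finitely many centre and saddle tangencies. Every other time has one of three types:

* **I.** Some face contains a nontrivial circle or a non-normal arc.
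* **II.** Not type I, and after the circles are removed there is a bad curve.
* **III.** Not type I, and after the circles are removed all pieces are discs.

*Suppose type III occurs.* Remove the circles. By (N3), there are edge discs inside tetrahedra on both sides. By $(*)$, they are attached to the same long piece $C$. No other tetrahedron has a long piece, since its edge disc would violate $(*)$.

A chamber between parallel discs contains no edge disc, so $C$ has no parallel copy. The other pieces in its tetrahedron are therefore triangles. If $C$ met an edge three times, two consecutive segments would give edge discs on opposite sides meeting only on $\mathcal T^1$. So $C$ is an octagon, and the surface is almost normal.

**Step 3.** *Suppose type III never occurs.* Let $G\subset S$ be the union of the arcs of intersection with the faces. At a type II time, the rims are the frontier curves of a thin regular neighbourhood of $G$ in $S$.

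At a type I time, the *test curves* are the curves in faces that are boundaries of reducing discs or arcs of edge discs. At a type II time, they are the rims that bound reducing discs. Test curves exist by (N1) and (N2), and they are disjoint off $\mathcal T^1$. By $(*)$, all their discs lie on one side, which we call the *sign* of that time.

Again by $(*)$, the sign is $+$ at time 0 and $-$ at time 1. Centres do not affect the sign, so it changes at a saddle.

A saddle changes the curves in one face by a band move. The curves before and after it can be made disjoint on $S$, apart from endpoints. So the two adjacent times are not both of type I.

Nor are they both of type II. If the band joins two distinct normal arcs, then two cyclically consecutive points among their four endpoints lie on one edge, and the move creates a non-normal arc. Any other move between type II times involves only circles, or adds a trivial circle to an arc, or splits one off. It changes $G$ only by an isotopy, and so preserves the sign.

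Thus one adjacent time has type II, with sign $+$ say, and the other has type I, with sign $-$. Work at the type II time, with the circles removed. Let $\alpha$ be a test curve from the type I time. It is created by the band move, so it can be pushed off $G$ except at its endpoints. By $(*)$, it meets every rim that is a test curve. Hence $\alpha$ is the arc of an edge disc $E$, and it meets the union of all the rims in exactly two points.

Take a tetrahedron $\Delta$ with a bad curve. If there were only one such curve in $\partial\Delta$, then (N2) would give disjoint reducing discs on opposite sides. So there are two distinct innermost bad curves. Both of their rims meet $\alpha$, so each meets it exactly once. Let $D\subset\Delta$ be the reducing disc for one of them.

Compress $S$ along $D$, keeping all components, to get $S'$. This surface meets the faces in normal arcs. It has no closed piece, because the compressed piece has at least two boundary curves. We recover $S$ by attaching a tube with meridian disc $D$. Since $\partial D$ meets $\alpha$ once, $E$ guides this tube to a position parallel and arbitrarily close to the edge segment of $E$.

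A reducing disc for $S'$ would miss this tube and the shrunken discs $D$ and $E$. It would then be a reducing disc for $S$ violating $(*)$. So $S'$ has none. By (N2), its pieces are discs. A long piece would give an edge disc on a component with more than two punctures, and hence a reducing disc. So $S'$ is normal, and $S$ is isotopic to an almost normal surface. ∎

## 4. Small triangulations for Heegaard splittings

### Triads and amalgamation

Following [CG], a *triad* is a connected 3-manifold $Y$ with a decomposition
$$\partial Y=R_-\cup(\gamma\times[0,1])\cup R_+,$$
where $\gamma$ is a closed 1-manifold, $\partial R_-=\gamma\times0$ and $\partial R_+=\gamma\times1$. Any of these may be empty. In a triangulated triad, $R_\pm$ are subcomplexes. Call a triad *admissible* if $Y$ is irreducible and not $S^3$, and $R_\pm$ are incompressible with no sphere or disc components.

A *level surface* $F$ has boundary $\gamma\times\{\mathrm{pt}\}$ and divides $Y$ into a lower part $Y_1\supset R_-$ and an upper part $Y_2\supset R_+$. The components of these parts are triads. A connected level surface is a *Heegaard surface* if its two parts $W_\pm$ are compression bodies. This means that $W_\pm$ is a regular neighbourhood of the union of $R_\pm$ and a graph, called a *spine*.

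We use three standard facts; see also [SSS].

**(F1)** A spine is unique up to isotopy, edge slides, and collapses and expansions of edges. If the negative boundary is nonempty, the spine can be taken to consist of arcs.

**(F2)** If $R_\pm$ have no sphere components and $R_+$ is compressible in $Y$, then some compressing disc for $R_+$ misses a spine of $W_+$ consisting of arcs. Indeed, [CG, Lemma 1.1] gives a disc that meets the Heegaard surface in one circle and misses a complete disc system of $W_+$. Take a dual spine.

**(F3)** If $Y$ is irreducible and an essential curve on a Heegaard surface bounds discs on both sides, then the surface is stabilised. This follows from Waldhausen's theorem on $S^3$ [Wa].

Let $F$ be a level surface without spheres, and let $H_i$ consist of one Heegaard surface in each component of $Y_i$. Choose spines $G_i$, with disjoint endpoints, for the compression bodies between $F$ and $H_i$. The *amalgamation* [Sc] is $F$ tubed along $G_1$ and $G_2$. It is a Heegaard surface of $Y$.

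By (F1), it is well defined up to isotopy, because the endpoints of either spine can avoid those of the other while they slide over $F$ (compare [La1, §3]). Stabilising $H_i$ adds a trivial arc to $G_i$, and so stabilises the amalgamation.

For a surface without sphere components, let $c(F)$ be the sum of $1-\chi$ over its components. Compressing and discarding spheres strictly reduces $c$. If there are also no disc components, then $\beta(F)\le3c(F)$.

For a Heegaard surface $H$, put
$$J(H)=\chi(R_-)+\chi(R_+)-2\chi(H).$$
This is additive under amalgamation. In an admissible triad, $0\le J(H)\le2c(H)$.

The next lemma is the untelescoping of [CG, ST]. We include the proof for surfaces with boundary.

**Lemma 2.** *Let $H$ be a Heegaard surface of an admissible triad. Suppose $H$ is compressible, not strongly irreducible and not stabilised. Then $H$ is an amalgamation of some $H_1,H_2$ along an incompressible level surface $F$ such that:*

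* *all components of $Y_1$ and $Y_2$ are admissible;*
* *$c(F),c(H_1),c(H_2)\le c(H)$;*
* *each of $H_1,H_2$ has a component with $J>0$.*

*Proof.* If $H$ had no compressing disc on one side, it would be parallel to $R_-$ or $R_+$, and so incompressible. Hence there are disjoint nonempty systems $D_\pm\subset W_\pm$ of compressing discs. Compress $H$ along both and discard spheres, obtaining $F$. Choose the systems to minimise $c(F)$.

No discarded sphere has scars from both systems. Otherwise, a curve separating the two kinds of scars would be essential in $H$ and bound discs on both sides, contrary to (F3). So each discarded sphere bounds a ball of $W_+$ cut along $D_+$, or of $W_-$ cut along $D_-$.

Let $K_\pm$ be the union of a neighbourhood of $D_\pm$ with those balls lying in $W_\pm$. Then $F$ is a level surface with parts
$$Y_1=(W_--K_-)\cup K_+,\qquad Y_2=(W_+-K_+)\cup K_-.$$
The positive boundaries of $W_--K_-$ and $W_+-K_+$, pushed inwards, give Heegaard surfaces $H_1$ and $H_2$. The cores of $K_+$ and $K_-$ are spines $G_1$ and $G_2$, and the amalgamation is $H$.

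By (F3), the curves $\partial D_+$ remain essential in $H_1$. So some compression body between $H_1$ and $F$ is not a product, which gives a component with $J>0$. The same holds for $H_2$.

Suppose that $F$ compresses, say in $Y_1$. By (F2), we may rechoose $G_1$ and $G_2$ as nonempty systems of arcs missing a compressing disc $E$ for $F$. Tubing $F$ along them still gives $H$ up to isotopy. The meridian discs of the tubes, together with $E$, form disjoint nonempty systems on the two sides of $H$. They produce $F$ compressed along $E$, contradicting minimality.

So $F$ is incompressible. It has no disc components, because no curve of $\partial R_-$ bounds a disc in $Y$. The components of $Y_1$ and $Y_2$ are therefore admissible. ∎

### Schemes

A *scheme* in $Y$ consists of disjoint surfaces $F^1,\dots,F^k,\mathcal H$ without sphere components, where $k\geq 0$, such that:

* $F^j$ is a level surface in one component of $Y$ cut along $F^1\cup\dots\cup F^{j-1}$;
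* $\mathcal H$ consists of one Heegaard surface in each component of $Y$ cut along $\mathcal F=\bigcup F^j$.

Amalgamating along $F^k,\dots,F^1$ in turn gives a Heegaard surface of $Y$, well defined up to isotopy.

**Theorem 3.** *Let $Y$ be an admissible triad triangulated with $n$ tetrahedra, and let $H$ be a Heegaard surface with $c(H)=c$. Then $H$ is obtained, by zero or more stabilisations, from the amalgamation of a scheme that is a subcomplex of a triangulation of the triad with $O((n+c)^8)$ tetrahedra.*

*Consequently, up to homeomorphism of the triad, there are at most $2^{O((n+c)^9)}$ such surfaces $H$.*

*Proof.* Repeatedly destabilise or apply Lemma 2. Destabilising reduces $J$. Lemma 2 splits $J$ into nonnegative summands, at least two of them positive. So the process ends, after $k\le J(H)\le2c$ applications of the lemma.

We get a scheme whose amalgamation stabilises to $H$. The surface $\mathcal F$ is incompressible, with $\beta(\mathcal F)=O(c^2)$. There are $O(c^2)$ complementary triads $Y'$, all admissible. The Heegaard surface $H'$ in each is incompressible or strongly irreducible, with $\beta(H')=O(c)$.

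No component of $\mathcal F$ lies in a ball. Nor does any $H'$ lie in a ball in $Y'$, since irreducibility of compression bodies would then force $Y'=S^3$.

To obtain sparse boundary we use the following *layering*. Attach $R_+\times[0,k]$ to $R_+$, triangulated as $k$ layers of prisms. This multiplies the number of tetrahedra by $O(k+1)$. It changes neither the triad, up to homeomorphism, nor the triangulations of $R_\pm$. The curves $\partial R_+\times\{j-\frac12\}$, $1\le j\le k$, are normal and together meet each edge at most once.

Layer $Y$, and isotope $\partial\mathcal F$ onto some of these curves. Apply Proposition 1(1) and then Theorem C. This makes $\mathcal F$ a subcomplex of a triangulation of the triad with
$$n_1=O((cn+c^2)^2)=O((n+c)^4)$$
tetrahedra.

Cut along $\mathcal F$. Add one layer to each $Y'$, and apply Proposition 1 and Theorem C to $H'$. The total number of tetrahedra becomes
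$$O((n_1+c^3)^2)=O((n+c)^8).$$

Each simplex $\sigma$ of $\mathcal F$ is still a subcomplex on both sides, though it may be subdivided differently on each. Reglue by inserting $\mathcal F\times I$ and coning off the cells $\sigma\times I$ in order of dimension. This costs only a constant factor and proves the first assertion.

Label each triangle by the surface containing it, if any, among $R_-,R_+,F^1,\dots,F^k,\mathcal H$. Label each tetrahedron according to whether it lies in an upper or a lower compression body. There are $2^{O(s\log s)}$ such labelled complexes with at most $s$ tetrahedra. Amalgamation and stabilisation are well defined, so the labelled complex and the number $c$ determine $H$ up to homeomorphism of the triad. ∎

**Remark.** Taking $\partial Y=\emptyset$ shows that a closed irreducible 3-manifold with $n$ tetrahedra has at most $2^{O((n+g)^9)}$ genus $g$ Heegaard splittings up to homeomorphism. (For $S^3$, use [Wa].) Finiteness here is due to Johannson [Jo] and Li [Li], by different methods.

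## 5. Proofs of Theorem A and Corollary B

### Bridge surfaces as Heegaard surfaces

Suppose a bridge surface has $b_i\ge1$ bridges on the $i$th component of $L$. On the $i$th boundary torus, take $2b_i$ disjoint meridional annuli and assign them alternately to $R_-$ and $R_+$. By hypothesis, this makes $X$ an admissible triad.

The exteriors of trivial arc systems in handlebodies are exactly the compression bodies whose negative boundary consists of annuli. So bridge surfaces with these numbers $b_i$ correspond to Heegaard surfaces of this triad. For members of $\mathcal B$ we have $c\le2g+2b$, and there are at most $2^b$ vectors $(b_i)$. A homeomorphism of the triad preserves meridians, and so extends to $(M,L)$.

The triad has a triangulation with $O(t+b)$ tetrahedra. To see this, remove a derived neighbourhood of $L$ from a bounded subdivision of $M$. On each boundary torus, choose a simplicial meridian $\mu$ and a simplicial curve $\lambda$ crossing it once. Attach a collar whose outer torus is a grid with $O(b_i)$ triangles containing the required annuli. The annuli $\mu\times I$ and $\lambda\times I$, taken to end on grid lines, cut the collar into a ball. Triangulate these annuli, cone off the ball, and subdivide twice.

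### Proof of (d)

A weakly incompressible bridge surface is strongly irreducible unless it has type $(0,1)$. In that case it is an incompressible annulus parallel to $R_-$, which is unique up to isotopy. In either case, add one layer to the triangulation above, and apply Proposition 1 and Theorem C. ∎

### Proof of (c)

The count follows from Theorem 3. For the list, we use the following classical algorithms.

* Irreducibility, incompressibility of a boundary subsurface, and being a ball are decidable, and compressing discs can be found [JT; Ma, Chapters 4–5].
* Homeomorphism of Haken manifolds with boundary pattern is decidable (Haken, Hemion and Matveev; see [Ma, §6.1]).

In particular, compression bodies can be recognised: cut along compressing discs for the positive boundary until none remain, and test whether the pieces are balls and products.

Enumerate the labelled complexes within the size bound $O(N^8)$ of Theorem 3. Keep those that describe a scheme in an admissible triad $Y$ such that:

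* $\partial Y$ consists of tori, each meeting $R_-$ and $R_+$;
* each of $R_\pm$ consists of at most $b$ annuli, essential in $\partial Y$;
* some homeomorphism $Y\to X$ takes the cores of these annuli to meridians.

All these conditions are decidable. For the last, use one core curve on each torus as the boundary pattern.

For each complex kept, construct the amalgamation and a homeomorphism to $X$. The required spines, product structures and homeomorphism exist and are PL, so exhaustive search through subdivisions and simplicial maps finds them. Output those of the resulting surfaces and their stabilisations that have genus at most $g$.

Every surface output lies in $\mathcal B$. By Theorem 3, every equivalence class is represented. ∎

### Proof of (a) and (b)

Let $H_1,\dots,H_q$ be the list from (c). Construct a triangulation of $X$ in which every $H_j$ is a subcomplex, as are $2b$ disjoint meridians on each boundary torus. Let $\mathcal T$ be its second barycentric subdivision.

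For (b), let $W$ be one side of $H_j$. It is a full subcomplex. Let $f:X\to[0,1]$ be the simplicial map that is 0 on the vertices of $W$ and 1 on all other vertices. Then $f^{-1}(1/2)$ is a normal surface isotopic to $H_j$ that meets each edge at most once.

This surface crosses an edge with an endpoint $v\in\operatorname{int}X$. Tube it along that edge to a small vertex-linking sphere about $v$. The result is almost normal, is isotopic to $H_j$, and meets each edge at most twice.

For (a), push each chosen meridian slightly to one side. The resulting curves are normal and together meet each edge at most once. The boundary of any bridge surface with at most $b$ bridges can be isotoped onto some of them. If the surface is strongly irreducible, apply Proposition 1(2). Otherwise it has type $(0,1)$, is unique up to isotopy, and is covered by (b). ∎

### Proof of Corollary B

(1) A non-split link in $S^3$ satisfies the hypotheses of Theorem A. For fixed $g$, run the algorithm of (c) with $b=1,2,\dots$ until the list is nonempty. Taking $g=0$ gives the bridge number.

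An arbitrary link can be decomposed algorithmically into non-split sublinks by normal surface theory [JT, Ma]. Bridge number is the least number of maxima, so it is additive under split union.

(2) If $X$ is hyperbolic, the hypotheses of Theorem A hold. The mapping class group of $X$ is finite, by Mostow–Prasad rigidity and Waldhausen's theorem that homotopic homeomorphisms of $X$ are isotopic. So each equivalence class contains finitely many isotopy classes. Apply the construction in the proof of (b) to representatives of all of them. ∎
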